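\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\nc}{\newcommand}
\nc{\ggo}{\mathfrak g}\nc{\kg}{\mathfrak k}\nc{\lgo}{\mathfrak l}\nc{\ag}{\mathfrak a}
\nc{\pg}{\mathfrak p}\nc{\ngo}{\mathfrak n}\nc{\hg}{\mathfrak h}\nc{\ug}{\mathfrak u}
\nc{\sg}{\mathfrak s}\nc{\vg}{\mathfrak v}\nc{\wg}{\mathfrak w}\nc{\fg}{\mathfrak f}
\nc{\ig}{\mathfrak i}\nc{\tg}{\mathfrak t}\nc{\zg}{\mathfrak z}\nc{\rg}{\mathfrak r}
\nc{\RR}{\mathbb R}\nc{\ZZ}{\mathbb Z}\nc{\la}{\langle}\nc{\ra}{\rangle}
\nc{\hca}{\mathcal H}\nc{\yca}{\mathcal Y}\nc{\loc}{\mathrm{loc}}
\nc{\Ric}{\operatorname{Ric}}\nc{\scal}{\operatorname{scal}}\nc{\tr}{\operatorname{tr}}
\nc{\ad}{\operatorname{ad}}\nc{\vol}{\operatorname{vol}}\nc{\Vol}{\operatorname{Vol}}
\nc{\dv}{\operatorname{div}}\nc{\rad}{\operatorname{rad}}\nc{\sr}{\operatorname{sr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
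\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\title[Recollapse of homogeneous universes]{Spatially homogeneous spacetimes and the
closed universe recollapse conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the spatially homogeneous case of the closed universe recollapse problem in every
dimension: the vacuum development of locally homogeneous data on a closed manifold
recollapses if and only if the manifold is not aspherical. More generally, a spacetime whose
slices are orbits of a unimodular Lie group has a finite lifetime unless their universal
cover is a Euclidean space. This holds under an energy condition which allows perfect
fluids and collisionless matter. The proof combines a monotone quantity, built from the
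moment map stratum of a nilpotent ideal, with a compactness theorem for blow-downs which
needs no curvature bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question on the global behavior of the Einstein equations is the closed universe
recollapse conjecture of Barrow, Galloway and Tipler \cite{BGT}. It was formulated for three
space dimensions, and may be summarized as follows:

\begin{quote}
A spatially closed universe with ordinary matter, whose topology allows positive scalar
curvature, cannot expand forever.
\end{quote}

For spatially homogeneous spacetimes of dimension $3+1$ this is known. The classification of
homogeneous $3$-manifolds leaves two cases: Kantowski--Sachs models (see \cite{Bu2}) and
Bianchi IX models, for which it is the theorem of Lin and Wald \cite{LW} (see also
\cite{Re}). The strong energy condition alone is not enough \cite{CH}. In higher dimensions,
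the complementary question of geodesic completeness of expanding homogeneous models is
studied in \cite{GR,Gu}, and the Ricci flow analogue of recollapse for compact homogeneous
spaces is proved in \cite{Bo}. We know of no recollapse theorem for general homogeneous
slices of any dimension $n\geq4$, even when the symmetry group is compact.

In this paper we solve the homogeneous problem in all dimensions. Consider a metric
$-dt^2+g(t)$ on $J\times M$, where $J$ is an interval and the $g(t)$ are invariant metrics on
a homogeneous space $M=G/K$ of dimension $n\geq3$. Let $\rho$ be the Ricci curvature of the
spacetime in the direction $\partial_t$, and let $S$ be the symmetric operator given by its
Ricci tensor on $TM$. Our energy condition is
\begin{equation}\label{EC}
|\tr SE|\leq |E|_\star\,\rho\quad\text{for all symmetric }E\geq0,\qquad
|E|_\star:=\max\Big\{\|E\|_{op},\tfrac{\tr E}{n-2}\Big\}.
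\end{equation}
It holds in vacuum, for collisionless matter, and for possibly tilted perfect fluids whose
pressure lies between $0$ and the energy density (see Remark \ref{matter}). The cosmological
constant is zero throughout.

\begin{theorem}\label{main}
Let $M=G/K$ be simply connected, with $G$ connected and unimodular and $K$ compact. Assume
that $-dt^2+g(t)$, $t\in J$, satisfies \eqref{EC}. If $M$ is not diffeomorphic to a Euclidean
space, then $J$ is bounded.
\end{theorem}

Initial data on a manifold are {\it locally homogeneous} if their lift to the universal cover
has a transitive symmetry group. On a closed manifold this group is automatically unimodular.

\begin{corollary}\label{closed}
Consider locally homogeneous vacuum data on a closed connected manifold $\Sigma$ of
dimension $n\geq 3$.
\begin{itemize}
\item[(i)] If $\Sigma$ is not aspherical, then the maximal globally hyperbolic development is
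$J\times\Sigma$ with $J$ bounded, and the mean curvature of the slices decreases strictly
from $+\infty$ to $-\infty$. Thus the universe expands from a crushing singularity to a
maximal slice, and recollapses to another crushing singularity.
\item[(ii)] If $\Sigma$ is aspherical, then the development is either flat and static, or it
expands for infinite proper time in one time direction.
\end{itemize}
\end{corollary}

\begin{remark}
The metrics need not be diagonal, and both the radical and the Levi factor of $G$ are
allowed to be noncompact. We claim nothing about non-unimodular groups or inhomogeneous
spacetimes.
\end{remark}

The starting point is the idea behind the structure theory of homogeneous Ricci solitons of
Lafuente and Lauret \cite{LL}, which goes back to \cite{La}. The stratum $\beta$ of a
nilpotent ideal provides an operator $E=I+\beta/\|\beta\|^2$ on that ideal such that
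$$
\tr\Ric E\geq0,\qquad \tr E^2=\tr E.
$$
In \cite{LL} these two facts force equality in a Cauchy--Schwarz inequality. In Section
\ref{flow} we show that they produce a monotone quantity for the Einstein equations, which is
constant only on self-similar spacetimes whose slices are expanding algebraic solitons. For
$E=0$ it is the reduced Hamiltonian of Fischer and Moncrief \cite{FM}, and for torus
symmetries there are related formulas in \cite{Lo}. Such solitons are Euclidean spaces, by
\cite{LL} and the solution of the Alekseevskii conjecture by B\"ohm and Lafuente \cite{BL2}.

Two obstacles remain. First, blow-downs need not have bounded curvature, as they may
oscillate faster and faster (see \cite{Ri} for Bianchi VIII). In Section \ref{limits} we
average the oscillations out, at the price of enlarging the symmetry group and adding matter
which still satisfies \eqref{EC}. The mechanism is the one known from high frequency
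gravitational waves \cite{Is,Bu1} and from strong constraining forces \cite{RU}. Second,
topology may be lost in a limit, as happens for a sphere whose radius tends to infinity. This
is dealt with in Section \ref{growth}. The proofs are completed in Section \ref{proofs}. We
borrow the $\beta$-weighted volume, and the idea of maximizing the isotropy among limits,
from the work of B\"ohm and Lafuente on the Ricci flow \cite{BL1}.

\section{Algebraic aspects of unimodular homogeneous spaces}\label{alg}

By a {\it pair} $(\lgo,\ag)$ we mean a unimodular real Lie algebra $\lgo$ with a subalgebra
$\ag$ of codimension $n$, such that $\ad\ag$ integrates to an action of a compact connected
group $A$ with Lie algebra $\ag$, and $\ag$ acts faithfully on $\lgo/\ag$. The Killing form
$B$ is negative definite on $\ag$, and we always use the decomposition
$$
\lgo=\ag\oplus\pg,\qquad B(\ag,\pg)=0.
$$
Every nilpotent ideal lies in $\ker B\subset\pg$. A {\it metric} is an $A$-invariant inner
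product $g$ on $\pg\simeq\lgo/\ag$. It defines a locally homogeneous Riemannian manifold.

Write $\mu=\mu_\pg+\mu_\ag$ for the bracket on $\pg\times\pg$, fix an invariant norm on $\ag$,
and put
$$
\omega(g)=|\mu_\pg|_g+|\mu_\ag|_g^{1/2}.
$$
Then $\omega(\lambda^{-2}g)=\lambda\,\omega(g)$. The sectional curvature is bounded by
$C\omega^2$, and the spectral radius satisfies $\sr(\ad X)\leq C\omega|X|_g$ for $X\in\pg$. If
$A$ and its representation on $\pg=\RR^n$ are fixed, a limit of brackets of pairs is again
the bracket of a pair.

By \cite[7.38]{Be} and \cite[Section 2]{LL}, for any $E\in\operatorname{End}(\pg)$ commuting
with $A$,
\begin{equation}\label{ric}
\tr\Ric E=\tfrac14\la\pi(E)\mu_\pg,\mu_\pg\ra-\tfrac12\tr B_\pg E
=-\tfrac12\tfrac{d}{ds}\big|_0\scal\big((e^{sE})^*g\big),
\end{equation}
where $B_\pg$ is the operator defined by $B$ and
$\pi(E)\mu=E\mu-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot)$. If $X\in\pg$ is fixed by $A$, then
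$e^{\ad X}$ is an automorphism which fixes $\ag$ and preserves $\pg$. Hence
\begin{equation}\label{gauge}
\tr(\Ric\ad X)=0.
\end{equation}

A {\it weighted filtration} consists of ideals $\ngo_1\supset\dots\supset\ngo_l$ of $\lgo$ and
numbers $0=e_0<e_1<\dots<e_l$ such that $[\ngo_i,\ngo_j]\subset\sum_{e_k\geq e_i+e_j}\ngo_k$.
In particular $\ngo_1$ is nilpotent. If $\Pi_i$ is the $g$-orthogonal projection of $\pg$ onto
$\ngo_i$, we set
$$
E=E_g=\sum(e_i-e_{i-1})\Pi_i,\qquad u(g)=\sum(e_i-e_{i-1})\log\vol_g(\ngo_i).
$$
Here $\vol_g$ is the volume of a fixed basis. The same notation is used for subquotients of
$\pg$. The next lemma is a version of \cite[Lemma 2.3]{LL}.

\begin{lemma}\label{pie}
We have $\tr\Ric E\geq0$. If equality holds, then $E$, extended by zero on $\ag$, is a
derivation of $\lgo$.
\end{lemma}

\begin{proof}
Since $B_\pg E=0$, in an orthonormal eigenbasis with eigenvalues $E_a$ we have
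$4\tr\Ric E=\sum(E_c-E_a-E_b)(\mu_{ab}^c)^2$. Each term is nonnegative, because the $\ngo_i$ are
ideals and form a weighted filtration. Equality means that $E$ is a derivation of $\mu_\pg$.
Moreover, $E$ commutes with $\ad\ag$ and $\mu_\ag(\ngo_1,\pg)=0$.
\end{proof}

\begin{lemma}\label{beta}
Let $\ngo$ be a nilpotent ideal of dimension $d\leq n-2$. There is a weighted filtration with
$\ngo_1=\ngo$ such that, for $h:=n-\tr E$,
\begin{equation}\label{Eprop}
\tr E^2=\tr E,\qquad h\geq2,\qquad |E|_\star\leq h-1.
\end{equation}
Moreover, there is a constant $C$ such that every metric with $\omega(g)\leq1/\lambda$
satisfies
\begin{equation}\label{betavol}
\log\vol_g(\ngo)-u(g)\geq(d-\tr E)\log\lambda-C.
\end{equation}
\end{lemma}

\begin{proof}
If $\ngo$ is abelian, take $l=1$ and $e_1=1$. Otherwise, let $\beta$ and the basis of $\ngo$ be
as in Theorem \ref{strata}. Let the $e_i$ be the eigenvalues of $I+\beta/\|\beta\|^2$, and let
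$\ngo_i$ be the sum of the eigenspaces with eigenvalue at least $e_i$. This is a weighted
filtration by parts (ii)--(iv) of that theorem. By part (i),
$$
\tr E^2=\tr E=d-\|\beta\|^{-2},\qquad \|E\|_{op}\leq1+\|\beta\|^{-2}\leq h-1.
$$
Also $\tr E\leq n-2$, so \eqref{Eprop} follows.

Write $g|_\ngo=\la q\cdot,q\cdot\ra$, with $q$ lower triangular with positive diagonal, and let
$\nu$ be the bracket of $\ngo$. The part of $q$ which commutes with $\beta$ has the form
$e^{s\beta}k$, where $k\in H_\beta$ and $s\|\beta\|^2=\sum\beta_a\log q_{aa}$. The component of
$q\cdot\nu$ of $\pi(\beta)$-eigenvalue $\|\beta\|^2$ is $e^{s\|\beta\|^2}k\cdot\nu_0$. Thus part
(v) gives $e^{s\|\beta\|^2}\leq C|q\cdot\nu|\leq C/\lambda$. The left side of \eqref{betavol}
equals $-s$.
\end{proof}

We now describe the pairs which govern fast oscillations.

\begin{lemma}\label{flat}
Assume that $\mu\neq0$ and that $g$ is Ricci flat.
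\begin{itemize}
\item[(i)] $\pg=\vg\ltimes\wg$ is an ideal, where $\wg=\ker B$ and $\vg=\wg^\perp\neq0$ are
abelian and $[\ag,\vg]=0$. For $0\ne X\in\vg$, the operator $\ad X|_\pg$ is skew-symmetric and
is not the action of an element of $\ag$.
\item[(ii)] Let $\Xi$ be the space of $A$-fixed vectors in $[\vg,\wg]$. Every Ricci flat
metric is uniquely of the form $(e^{\ad\xi})^*x$, with $\xi\in\Xi$ and $x$ an
$\ad\vg$-invariant metric.
\end{itemize}
\end{lemma}

\begin{proof}
A Ricci flat locally homogeneous space is flat \cite{AK,Sp}. So $\lgo$ is a transitive
subalgebra of $\mathfrak{so}(n)\ltimes\RR^n$. Let $\wg=\lgo\cap\RR^n$. The algebra
$\rg=\lgo/\wg\subset\mathfrak{so}(n)$ is reductive and acts transitively on the Euclidean space
$\RR^n/\wg$. The fixed point set of $[\rg,\rg]$ there is nonempty and invariant, so it is
everything. Thus $\rg$ acts through a transitive abelian algebra, hence by translations.

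It follows that $\ag$ is an ideal of $\rg$ with abelian quotient, and that $\rg$ acts
faithfully on $\wg$. So $B$ induces a negative definite form on $\rg$, and $\pg/\wg$ is a
central ideal of $\rg$ complementary to $\ag$. As all linear parts vanish on $\wg^\perp$, part
(i) follows.

Let $g'$ be another Ricci flat metric. By (i), the $g'$-orthogonal complement of $\wg$ is
abelian, $A$-fixed and acts skew-symmetrically. It is the graph of a map
$\tau_0+\tau_1:\vg\to\wg$, where $\tau_0$ has values in the center of $\pg$ and $\tau_1$ in
$[\vg,\wg]$. We have $[X,\tau_1X']=[X',\tau_1X]$, and a generic $\ad X$ is invertible on
$[\vg,\wg]$. So $\tau_1X=[X,\xi]$ for some $\xi\in\Xi$, and $(e^{-\ad\xi})^*g'$ is
$\ad\vg$-invariant. The vector $\xi$ is determined by the condition
$g'(e^{-\ad\xi}\vg,[\vg,\wg])=0$.
\end{proof}

In this situation we call a tensor {\it neutral} if it is $\ad\vg$-invariant, and {\it charged}
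if its average over the closure of $e^{\ad\vg}$ is zero. For a neutral metric $x$, let $\yca_x$
be the space of charged $A$-invariant symmetric forms $y$ such that
\begin{equation}\label{slice}
\tr(x^{-1}y\,\ad\eta)=0\qquad\forall\eta\in\Xi.
\end{equation}
The Levi-Civita connection of $x$ is the flat connection $\nabla_X=\ad X_\vg$, where $X_\vg$ is
the projection along $\wg$. In particular $|\nabla y|\geq|y|/C$ for charged $y$, locally
uniformly in $x$. Define $\Gamma_y\geq0$ by
$x(\Gamma_yX,X')=\frac14\la\nabla_Xy,\nabla_{X'}y\ra$.

\begin{lemma}\label{expansion}
If $y\in\yca_x$, and $E$ is $x$-symmetric, neutral and $A$-invariant, then
$$
\tr(\Ric_{x+y}x^{-1}y)=\tfrac12|\nabla y|^2+O(|y|^3),\qquad
\tr(\Ric_{x+y}E)=-\tr\Gamma_yE+O(|y|^3).
$$
\end{lemma}

\begin{proof}
We compute on the unimodular group with Lie algebra $\pg$, where left-invariant vector fields
are divergence free. A charged $y$ is trace free. So the usual second order expansion of the
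Einstein--Hilbert density at a flat metric gives, for all charged $y$,
$$
\scal(x+y)=-\tfrac14|\nabla y|^2+\tfrac12|\dv y|^2+O(|y|^3).
$$
The vector dual to $\dv y$ is charged and $A$-fixed, so it lies in $\Xi$. Also
$\dv y(\eta)=\pm\tr(x^{-1}y\ad\eta)$. Hence $\dv y=0$ for $y\in\yca_x$, and the second term has
vanishing differential there. Differentiating in the direction $y$ and using \eqref{ric}
gives the first formula. For the second, pull back both $x$ and $y$ by $e^{sE}$. Since $E$
commutes with $\ad\vg$, the form $\la\nabla_Xy,\nabla_{X'}y\ra$ does not change, and only the
metric used to take its trace does. So $|\nabla y|^2$ has derivative $-8\tr\Gamma_yE$.
\end{proof}

We close with a topological criterion. For a semisimple Lie algebra $\sg$, let $\kappa(\sg)$
be the dimension of a maximal compact subgroup of its simply connected group. Recall that a
homogeneous Riemannian manifold is contractible if and only if it is diffeomorphic to $\RR^n$.

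\begin{lemma}\label{top}
Let $\lgo$ have Levi factor $\sg$ and simply connected group $\widetilde G$. Assume that the
connected subgroup $\widetilde A$ with Lie algebra $\ag$ is closed. Then
$\dim[\ag,\ag]\leq\kappa(\sg)$, with equality if and only if $\widetilde G/\widetilde A$ is
contractible.
\end{lemma}

\begin{proof}
Choose maximal compact subgroups $A_c\subset G_c$ of $\widetilde A$ and $\widetilde G$ (see
\cite{HN}). Then $\widetilde G/\widetilde A$ is homotopy equivalent to the closed manifold
$G_c/A_c$. The group $G_c$ is simply connected, hence semisimple, and has dimension
$\kappa(\sg)$. The semisimple part of the Lie algebra of $A_c$ is $[\ag,\ag]$.
\end{proof}

\section{Spatially homogeneous spacetimes}\label{flow}

For a path of metrics $g(t)$, put $L=\frac12g^{-1}g'$, $H=\tr L$ and $V=\vol_g(\pg)$, so that
$H=V'/V$. The Gauss and Riccati equations for $-dt^2+g(t)$ read
\begin{equation}\label{einstein}
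L'+HL+\Ric=S,\qquad H'+|L|^2=-\rho.
\end{equation}
They are invariant under time reversal and under the rescalings $\lambda^{-2}g(\lambda t)$.
Condition \eqref{EC} implies $\rho\geq0$ and $|S|\leq C\rho$. In particular $H'\leq-H^2/n$, so a
solution which exists for all large $t$ has $H\geq0$.

\begin{remark}\label{matter}
Condition \eqref{EC} defines a convex cone. For matter with energy density $\varepsilon$ and
spatial stress $T\geq0$ such that $\delta:=\varepsilon-\tr T\geq0$, the Einstein equations give
$\rho=\tr T+\frac{n-2}{n-1}\delta$ and $S=T+\frac{\delta}{n-1}I$. So \eqref{EC} holds. This
covers dust and collisionless matter. A perfect fluid with velocity $U$ and pressure $p$
between $0$ and its rest energy density is the sum of dust and a stiff fluid. The latter has
Ricci tensor $2p\,U^\flat\otimes U^\flat$, for which $S\geq0$ and $\tr S\leq\rho$.
\end{remark}

\begin{definition}
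A {\it weak solution} on a pair is a path of metrics $g\in H^1_\loc(0,\infty)$ with $H\geq0$,
such that the distributions $\rho,S$ in \eqref{einstein} are measures satisfying \eqref{EC}
for all continuous $g(t)$-symmetric $E(t)\geq0$.
\end{definition}

For a weak solution $L$ has locally bounded variation, and $0\leq H\leq n/t$. So for test
functions $\varphi\geq0$ we have the scale invariant bound
\begin{equation}\label{apriori}
\int\varphi\,(|L|^2+\rho)=\int H\varphi'\leq n\int|\varphi'|/t.
\end{equation}

Fix a weak solution and a filtration as in Lemma \ref{beta}. With $E=E_{g(t)}$ and $u=u(g(t))$,
define
$$
P=I-E,\quad b=(Ve^{-u})^{1/h},\quad \ell=b'/b,\quad Z=L-\ell P,\quad Q=b\,(H-\ell).
$$
We have $u'=\tr LE$ and $H=h\ell+u'$, so $Q=(h-1)b'+bu'$. By \eqref{Eprop},
$\tr P^2=\tr P=h$. Since $\tr LP=h\ell$, it follows that $|L|^2=h\ell^2+|Z|^2$.

\begin{proposition}\label{mono}
As measures,
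\begin{equation}\label{Q}
\frac hb\,Q'=-(u')^2-(h-1)(|Z|^2+\rho)+(u''+Hu')\ \leq\ -(u')^2.
\end{equation}
\end{proposition}

\begin{proof}
Differentiating $hQ=b((h-1)H+u')$ gives
$$
\tfrac hb\,Q'=\ell\big((h-1)H+u'\big)-(h-1)(h\ell^2+|Z|^2+\rho)+u''.
$$
The terms involving $\ell$ add up to $h\ell u'=Hu'-(u')^2$, which proves the identity.

The orthogonal projection onto a fixed subspace satisfies $\Pi'=2\Pi L(I-\Pi)$. As $P$ commutes
with $\Pi_i$, we have $\tr L\Pi_i'=2|\Pi_iZ(I-\Pi_i)|^2\leq|Z|^2$. Hence
$$
u''+Hu'=\tr SE-\tr\Ric E+\tr LE'\leq|E|_\star(\rho+|Z|^2),
$$
by \eqref{EC} and Lemma \ref{pie}. Now use \eqref{Eprop}.
\end{proof}

\begin{proposition}\label{rigid}
Assume that $b(\lambda_k)\geq\lambda_k/C$ and $\omega(g(\lambda_k))\leq C/\lambda_k$ for some
$\lambda_k\to\infty$. Identify $(\pg,\lambda_k^{-2}g(\lambda_k))$ with $\RR^n$ by $A$-equivariant
isometries. Then the brackets and the filtrations subconverge, and in the limit $E$ is a
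derivation and $\Ric=c(I-E)$ with $c<0$.
\end{proposition}

\begin{proof}
Suppose that $Q(t_1)<0$ for some $t_1$. Then $0\leq H\leq\ell$ after $t_1$. Multiplying
$H'\leq-h\ell^2$ by $t$ and integrating by parts, we get
$$
h\,\frac{\big(\log b(\lambda)-\log b(t_1)\big)^2}{\log(\lambda/t_1)}
\leq h\int_{t_1}^\lambda t\ell^2\leq C+\log b(\lambda).
$$
This fails at $\lambda=\lambda_k$ for large $k$, since $h\geq2$. So $Q$ decreases to a limit
$q\geq0$, and $\int_1^\infty b(u')^2<\infty$. From $(h-1)b'=Q-bu'$ we obtain
$b'\leq Q+\frac b{2t}+\frac t2b(u')^2$, that is,
$$
(t^{-1/2}b)'\leq t^{-1/2}Q+\tfrac12t^{1/2}b(u')^2.
$$
Thus $\limsup b/t\leq2q$. In particular $q>0$, and $b(\lambda_k)/\lambda_k$ is bounded above and
below.

By \eqref{apriori}, the paths $\lambda_k^{-2}g(\lambda_kt)$ subconverge locally uniformly, and so
do the functions $b_k(t)=b(\lambda_kt)/\lambda_k$, to a positive limit. The corresponding
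quantities $Q_k(t)=Q(\lambda_kt)$ tend to $q$. The inequality in \eqref{Q} gives $u_k'\to0$ in
$L^2_\loc$. The identity in \eqref{Q} then shows that the nonnegative measures
$|Z_k|^2+\rho_k$ tend to zero. So $S_k\to0$, and $L_k$ converges in $L^2_\loc$.

In the limit, $(h-1)b'=q$ and $L=\ell P$. Hence $\ell>0$, $\ell'=-\ell^2$ and $H=h\ell$. Also
$\Pi_i'=0$, so $P$ is constant. Now \eqref{einstein} gives $\Ric=-(h-1)\ell^2P$. Since
$\tr PE=0$, Lemma \ref{pie} shows that $E$ is a derivation.
\end{proof}

The next two sections construct a weak solution to which this proposition applies.

\section{Structure of blow-down limits}\label{limits}

Let $M=G/K$ be as in Theorem \ref{main}. We may assume that the action is effective. As $K$ is
connected, $(\ggo,\kg)$ is a pair. Let $N=N(n)$ be the integer which will be fixed in the proof
of Theorem \ref{average}.

An {\it extension} is a pair obtained from $(\ggo,\kg)$ by finitely many steps
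$$
(\lgo,\ag)\longmapsto(\lgo\rtimes\RR\Omega,\ \ag\oplus\RR\Omega).
$$
Here $\Omega$ is a semisimple derivation which vanishes on $\ag$, preserves all ideals, has
eigenvalues in $i\ZZ$ of modulus at most $N$, and does not act on $\lgo/\ag$ as an element of
$\ag$. Thus $\lgo=\ggo\rtimes\tg$ and $A=K\times T^r$, with $r$ bounded in terms of $n$. Every
ideal of $\ggo$ is an ideal of $\lgo$. Since $\lgo/\ag=\ggo/\kg$, the metrics of an extension are
$G$-invariant metrics on $M$ with some additional symmetries.

As the weights are bounded, only finitely many representations of the groups $A$ on
$\ggo/\kg$ and on $\ggo/\rad\ggo$ occur, up to equivalence. In a sequence of extensions we
always assume that $A$ and these two representations are constant.

\begin{definition}
An {\it asymptotic solution} consists of extensions $(\lgo_j,\ag)$, equivariant
identifications of $\lgo_j/\ag$ with a fixed orthogonal $A$-module $\RR^n$, and paths of
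metrics $g_j$ on intervals exhausting $(0,\infty)$, such that:
\begin{itemize}
\item[(a)] $g_j$ is bounded in $H^1_\loc$ and converges locally uniformly to a path of metrics
$g$, with $g(1)$ the standard inner product and $H\geq0$;
\item[(b)] there are measures $\rho,S$ satisfying \eqref{EC} with respect to $g$, such that
$$
L_j'+H_jL_j+\Ric_{g_j}\to S,\qquad H_j'+|L_j|^2\to-\rho\qquad\text{in }H^{-1}_\loc.
$$
\end{itemize}
It is {\it convergent} if the brackets $\mu_j$ on $\ag\oplus\RR^n$ converge.
\end{definition}

We will use three facts about functions of one variable. Locally bounded sets of measures are
precompact in $H^{-1}_\loc$. Convergence to a measure in $H^{-1}_\loc$ is preserved under
multiplication by a locally uniformly convergent sequence which is bounded in $H^1_\loc$. A
bounded sequence in $L^2_\loc$ whose derivatives are precompact in $H^{-1}_\loc$ is precompact
in $L^2_\loc$.

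For a convergent asymptotic solution, the last fact gives $L_j\to L$ in $L^2_\loc$. So $g$ is a
weak solution on the limit pair. If $g(t)$ satisfies \eqref{EC} for all large $t$ and
$t_j\to\infty$, then the argument for \eqref{apriori} shows that a subsequence of the
{\it blow-downs} $t_j^{-2}g(t_jt)$, written in frames orthonormal at $t=1$, is an asymptotic
solution.

\begin{lemma}\label{rescale}
Let $g_j\to g$ be an asymptotic solution and let $\lambda_k>0$. If $j(k)\to\infty$ fast enough,
then a subsequence of $\lambda_k^{-2}g_{j(k)}(\lambda_kt)$, written in frames orthonormal for
$\lambda_k^{-2}g(\lambda_k)$, is an asymptotic solution.
\end{lemma}

\begin{proof}
By (b), $H'\leq-H^2/n$, so $H\leq n/t$. Thus \eqref{apriori} holds with $\int\varphi|L|^2$
replaced by $\lim\int\varphi|L_j|^2$. This bound is scale invariant. So the rescalings of
$g,\rho,S$ subconverge, and a diagonal argument applies.
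\end{proof}

We call this a {\it rescaling at} $\lambda_k$. The main result of this section is the following.

\begin{theorem}\label{average}
Let $(\lgo_j,g_j)$ be an asymptotic solution with $\omega_j:=\omega(g_j(1))\to\infty$. Along a
subsequence, there are an asymptotic solution $(\lgo_j\rtimes\RR\Omega_j,x_j)$ with group
$A\times S^1$, and $A$-fixed vectors $\zeta_j(t)\in\lgo_j$, such that
$g_j-(e^{\ad\zeta_j})^*x_j\to0$ locally uniformly.
\end{theorem}

\begin{proof}
We pass to subsequences without comment. The brackets
$\nu_j=\omega_j^{-1}(\mu_j)_\pg+\omega_j^{-2}(\mu_j)_\ag$ are obtained from $\mu_j$ by scaling
$\pg$, and they converge to some $\nu\neq0$. By (b), $\Ric_{g_j}=\omega_j^2\Ric^{\nu_j}_{g_j}$ is
bounded in $H^{-1}_\loc$. So every $g(t)$ is Ricci flat for $\nu$. Let $\vg,\wg,\Xi$ be given by
Lemma \ref{flat} for $\nu$ and $g(1)$.

\smallskip\noindent{\it The circle.}
Choose $X\in\vg$ separating the weights of $\vg$ on $\RR^n$, and let $i\Lambda$ be the spectrum
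of $\ad_\nu X$. Consider the maps $m:\Lambda\to\RR$ with $m(\alpha+\alpha')=m(\alpha)+m(\alpha')$
whenever $\alpha,\alpha',\alpha+\alpha'\in\Lambda$. They form a rational vector space which
contains the inclusion, so it has a basis of injective integer valued maps. Only finitely many
systems of equations occur for a given $n$. Thus such bases can be chosen with values bounded
by some $N(n)$.

Let $\Omega$ act as $im(\alpha)$ on the $i\alpha$-eigenspace. By Lemma \ref{flat}(i), we can pick
$m$ in the basis so that $\Omega$ is not the action of an element of $\ag$. For large $j$, the
eigenvalues of the derivation $\ad_{\nu_j}X$ form clusters around the points of $i\Lambda$. Let
$\Omega_j$ act as $im(\alpha)$ on the generalized eigenspaces of the cluster at $i\alpha$. These
spaces grade the complexified Lie algebra, so $\Omega_j$ is a real derivation. It vanishes on
$\ag$, and it preserves all ideals because it is a polynomial in $\ad_{\nu_j}X$. The spectral
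projections converge. So, after changing the frames by $A$-equivariant maps tending to $I$, we
may assume that $\Omega_j=\Omega$.

Thus $\lgo_j\rtimes\RR\Omega$ is an extension. As $m$ is odd and injective, a vector, bilinear
form or endomorphism is neutral exactly when it is $\Omega$-invariant. We write $[\,\cdot\,]_0$
for the neutral part.

\smallskip\noindent{\it Coordinates.}
For $\xi\in\Xi$, $x$ neutral and $y\in\yca_x$, put
$\Phi_j(\xi,x,y)=(e^{\ad_{\nu_j}\xi})^*(x+y)$. These maps converge smoothly to the map $\Phi$
defined by $\nu$. By Lemma \ref{flat}(ii), $\Phi$ is injective on $\{y=0\}$, and the image of this
set contains the path $g$. Moreover, $d\Phi$ is invertible there. Indeed, $\Xi$ is abelian for
$\nu$, and $\xi\mapsto(\ad_\nu\xi)\cdot x$ is injective because $\ad_\nu\xi$ is nilpotent and
nonzero for $\xi\neq0$. Its image is complementary to $\yca_x$ among the charged forms, by
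\eqref{slice}. By the inverse function theorem,
$$
g_j=\Phi_j(\xi_j,x_j,y_j),\qquad(\xi_j,x_j,y_j)\to(\xi,x,0)
$$
locally uniformly, with bounds in $H^1_\loc$. We have $x(1)=g(1)$, and $x(t)$ has the same volume
as $g(t)$. So $x_j$ satisfies (a), and it remains to prove (b).

Let $a_j=e^{\ad_{\nu_j}\xi_j}$, which is an inner automorphism for $\mu_j$ as well. Put
$\hat L_j=a_jL_ja_j^{-1}$ and $D_j=a_j'a_j^{-1}$. Conjugating the first equation in (b) gives
\begin{equation}\label{body}
\hat L_j'-[D_j,\hat L_j]+H_j\hat L_j+\Ric_{x_j+y_j}\to\hat S\qquad\text{in }H^{-1}_\loc,
\end{equation}
where $(\rho,\hat S)$ satisfies \eqref{EC} with respect to $x$. Put $Y_j=x_j^{-1}y_j$ and
$\bar L_j=\frac12x_j^{-1}x_j'$. Let $D^s_j$ be the $x_j$-symmetric part of $\ad_\nu\xi_j'$. Up to
errors which tend to zero in $L^2_\loc$,
\begin{equation}\label{split}
D_j=\ad_\nu\xi_j',\qquad \hat L_j=\bar L_j+\tfrac12Y_j'+D_j^s,
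\end{equation}
and $Y_j'$ is symmetric. The first summand of $\hat L_j$ is neutral and the other two are
charged. By \eqref{slice}, $\tr(Y_j'\ad_\nu\eta)=0$ for $\eta\in\Xi$. So the three summands are
mutually orthogonal, up to errors which tend to zero in $L^1_\loc$.

Pair \eqref{body} with $\ad_{\nu_j}\eta$. The Ricci term drops out by \eqref{gauge}. Hence
$\tr(\hat L_j\ad_{\nu_j}\eta)$ is precompact in $L^2_\loc$, and so is $\tr(D_j^s\ad_\nu\eta)$. It
follows that $\xi_j'\to\xi'$ and $D_j\to D:=\ad_\nu\xi'$ {\it strongly} in $L^2_\loc$.

\smallskip\noindent{\it Averaging.}
The map $y\mapsto\Ric^{\nu_j}_{x+y}$ is exactly equivariant under $e^{s\Omega}$. So its value at
$0$ is neutral, and its linear term is charged when $y$ is. Its Taylor coefficients converge
to those for $\nu$. Therefore Lemma \ref{expansion} gives
\begin{align}
\tr(\Ric_{x_j+y_j}Y_j)&=\big(\tfrac12+o(1)\big)\,\omega_j^2|\nabla y_j|^2,\label{v1}\\
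\tr\big((\Ric_{x_j+y_j}-\Ric_{x_j})E\big)&=-\omega_j^2\big(\tr\Gamma_{y_j}E+o(|y_j|^2)\big),
\label{v2}
\end{align}
for $E$ neutral, $A$-invariant and symmetric. For the same reason,
$[\Ric_{x_j+y_j}]_0-\Ric_{x_j}=O(\omega_j^2|y_j|^2)$.

Test \eqref{body} against $\varphi Y_j$, which is bounded in $H^1$ and tends to zero uniformly.
By \eqref{split} and \eqref{v1},
$$
\int\varphi\,(1+o(1))\,\omega_j^2|\nabla y_j|^2=\int\varphi\,|Y_j'|^2+o(1).
$$
Thus $\omega_jy_j$ is bounded in $L^2_\loc$. The operators $\omega_j^2\Gamma_{y_j}$ converge weakly
to a measure $\Gamma\geq0$, and $\frac14|Y_j'|^2$ converges weakly to $\tr\Gamma$.

Now take the neutral part of \eqref{body}. Since $D_j$ converges strongly and $Y_j'$ tends weakly
to zero, $[[D_j,\hat L_j]]_0$ converges weakly to the neutral part of $[D,D^s]=\frac12[D,D^*]$.
Using also the second equation in (b), we obtain in $H^{-1}_\loc$
$$
\bar L_j'+(\tr\bar L_j)\bar L_j+\Ric_{x_j}\to\bar S,\qquad
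(\tr\bar L_j)'+|\bar L_j|^2\to-\bar\rho.
$$
Here $\bar S$ is a neutral symmetric measure and, for $E$ as in \eqref{v2},
$$
\tr\bar SE=\tr\hat SE+\tr\Gamma E+\tfrac12\tr[D,D^*]E,\qquad
\bar\rho=\rho+\tr\Gamma+|D^s|^2.
$$
As $D^2=0$, both $\frac12DD^*$ and $\frac12D^*D$ have trace $|D^s|^2$. So
$|\tr\bar SE|\leq|E|_\star\bar\rho$ for such $E\geq0$. A general $E\geq 0$ may be replaced by its
average over $A\times S^1$, which does not increase $|E|_\star$.
\end{proof}

The dimension of $A$ is bounded. So after finitely many applications of the theorem, and
passing to a subsequence, any asymptotic solution becomes convergent. We call the result an
{\it averaging} of it.

\section{Volume growth of the reductive quotient}\label{growth}

Let $\sg=\ggo/\rad\ggo$, and let $W_1,\dots,W_q$ be the factors of a composition series of the
adjoint representation of $\ggo$. For an extension $\lgo$ and $X\in\lgo$, put
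$$
\chi(X)=(\tr\ad X|_{W_i})_i,\qquad
\phi(X)=(\ad X|_\sg,\chi(X))\in\bar\ggo:=\sg\oplus\chi(\ggo).
$$
Then $\phi$ is a homomorphism with solvable kernel, $\phi(\ggo)=\bar\ggo$ and $\chi(\ag)=0$. Let
$\bar G=\operatorname{Int}(\sg)\times\chi(\ggo)$. We use the Haar measure of the nondegenerate
invariant form $\bar B=B_\sg\oplus|\cdot|^2$. The images $\bar K\subset\bar A$ of $K$ and $A$ in
$\bar G$ are compact, and $\bar A/\bar K$ is a torus.

Every $G$-invariant metric $g$ on $M$ descends to $\bar G/\bar K$. Let $\hca_r(g)$ be the Haar
measure of the preimage in $\bar G$ of a ball of radius $r$.

A {\it marking} is a closed connected group $F$ with $\bar K\subset F\subset\bar A$. If $g$ is
$A$-invariant, then $M\to\bar G/F$ is a Riemannian submersion. Let $v_F(g)$ be the constant
density of the Riemannian measure of $\bar G/F$ with respect to the image of the Haar measure.
Thus
\begin{equation}\label{fubini}
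v_{\bar K}(g)=v_F(g)\,\Vol_g(F/\bar K).
\end{equation}
Both $\hca_r$ and $v_F$ are unchanged by the automorphisms $e^{\ad\zeta}$ of Theorem
\ref{average}, as these induce inner automorphisms of $\bar G$ which fix $\bar A$ pointwise.

\begin{lemma}\label{balls}
For a convergent asymptotic solution there is $C$ such that, for $x_j=g_j(1)$:
\begin{itemize}
\item[(i)] $\hca_2(x_j)\,v_F(x_j)\leq C$ for every marking $F$;
\item[(ii)] $\hca_2(x_j)\leq C$;
\item[(iii)] $\hca_{1/2}(x_j)\,v_{F_j}(x_j)\geq1/C$ for some marking $F_j$.
\end{itemize}
\end{lemma}

\begin{proof}
The sectional curvature of $x_j$ is bounded. By O'Neill's formula and Bishop's inequality,
balls of radius $2$ in $\bar G/F$ have bounded volume. This gives (i).

Give $\bar\ggo$ the quotient norm from $\lgo_j=\ag\oplus\RR^n$. Its bracket and the map $\chi$ are
uniformly bounded, and hence so is $\bar B$. The form $-B_\sg(\phi\,\cdot,\phi\,\cdot)$ on $\ag$ is
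independent of $j$ and has kernel $\ag\cap\ker\phi$. So on $\bar\ag=\phi(\ag)$ the quotient norm is
uniformly equivalent to the one defined by $-\bar B$. It follows that the form induced by $\bar B$
on $\bar\ag^\perp\simeq\bar\ggo/\bar\ag$ has bounded determinant. As the $\bar B$-volume of $\bar A$
is independent of $j$, we get $v_{\bar A}(x_j)\geq1/C$. Now (ii) follows from (i).

We next show that balls of radius $\frac14$ in $\bar G/\bar A$ have volume at least $1/C$. The
brackets being bounded, $(X,X')\mapsto\exp X\exp X'$ is a chart with uniform bounds, for $X$
in a ball of uniform radius in the norm-orthogonal complement of $\bar\ag$, and $X'$ in such a
ball in $\bar\ag$. So it suffices to see that if $X\in\bar\ggo$ is small and $\exp X\in\bar A$, then
$X\in\bar\ag$. Such an $X$ lies in $\sg$, and $e^{\ad X}$ has eigenvalues close to $1$. The
representation of $A$ on $\sg$ is independent of $j$, so $e^{\ad X}=e^{\ad X'}$ for some
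$X'\in\bar\ag$ with small eigenvalues. Then $X=X'$, by uniqueness of the principal logarithm.

The fibers of $\bar G/\bar K\to\bar G/\bar A$ are copies of the flat torus $\bar A/\bar K$. Let $k$ be
the number of vectors of length at most $1$ in its lattice, and let $F_j/\bar K$ be the subtorus
which they span. A ball of radius $\frac14$ in the torus has volume at least $1/(Ck)$. The
subtorus has a fundamental domain in a ball of bounded radius, and $k$ disjoint translates of
it lie in a slightly larger ball. So $\Vol(F_j/\bar K)\leq C/k$. By Fubini's theorem, a ball of
radius $\frac12$ in $\bar G/\bar K$ has volume at least $\Vol(F_j/\bar K)/C$. Now (iii) follows from
\eqref{fubini}.
\end{proof}

Consider an asymptotic solution with markings $F_j$, and put
$$
\fg_j=\big(\ggo\cap\phi^{-1}(\operatorname{Lie}F_j)\big)\oplus\tg\subset\lgo_j.
$$
This is a subalgebra containing $\ag$, and $\phi(\fg_j)=\bar\ag$. The quotient $\lgo_j/\fg_j$ is the
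tangent space of $\bar G/F_j$, and $\fg_j$ acts on it skew-symmetrically, through $\bar\ag$. We
call the asymptotic solution {\it marked} if the subspaces $\fg_j$ converge, say to
$\fg=\ag\oplus\pg_\fg$, of codimension $m$. Its {\it growth function} is
$$
\Theta(\lambda)=\lim_j\log\frac{v_{F_j}(\lambda^{-2}g_j(\lambda))}{v_{F_j}(g_j(1))}
=\log\frac{\vol_{g(\lambda)}(\pg/\pg_\fg)}{\lambda^m\vol_{g(1)}(\pg/\pg_\fg)}.
$$
Theorem \ref{average} preserves the markings and, along a subsequence, the function $\Theta$. A
rescaling at $\lambda_k$, with $j(k)$ large enough, has growth function
$\lim_k\big(\Theta(\lambda_k\lambda)-\Theta(\lambda_k)\big)$.

\begin{proposition}\label{marked}
Assume that $g(t)$, $t\geq1$, satisfies \eqref{EC}. Then there is a marked asymptotic solution
with $\Theta\geq0$ on $[1,\infty)$.
\end{proposition}

\begin{proof}
Put $\sigma(t)=-\log\hca_1(t^{-2}g(t))$. Any sequence of blow-downs has an averaging. So $\sigma$
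is bounded below, by Lemma \ref{balls}(ii). Hence there is $t_j\geq j$ at which
$\sigma(t)+j^{-1}\log t$ attains its maximum over $[1,t_j]$. Then
\begin{equation}\label{record}
\limsup_j\big(\sigma(\lambda t_j)-\sigma(t_j)\big)\leq0\qquad\text{for }0<\lambda\leq1.
\end{equation}
Let $x_j$ be an averaging of the blow-downs at $t_j$, and mark it by Lemma \ref{balls}(iii).
Thus $\sigma(t_j)\leq\log v_{F_j}(x_j(1))+C$.

We claim that $\Theta$ is bounded above on $(0,1]$. Given $\lambda_k\in(0,1]$, rescale at
$\lambda_k$, average, and apply Lemma \ref{balls}(i). Along a subsequence, with $j=j(k)$ as large
as we wish,
$$
\log v_{F_j}(\lambda_k^{-2}x_j(\lambda_k))\leq\sigma(\lambda_kt_j)+C.
$$
By \eqref{record}, a subsequence of $\Theta(\lambda_k)$ is bounded above. This proves the claim.

So $\Theta(\lambda)+k^{-1}\log\lambda\to-\infty$ as $\lambda\to0$. Choose $\lambda_k\leq1/k$ at which
this function attains its minimum over $[\lambda_k,1]$. Then
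$\Theta(\lambda_k\lambda)-\Theta(\lambda_k)\geq-k^{-1}\log\lambda$ for $1\leq\lambda\leq k$, and a
rescaling at $\lambda_k$ has the required property.
\end{proof}

\section{Algebraic solitons and the recollapse conjecture}\label{proofs}

Suppose that the brackets of a sequence of extensions $\lgo_j$ converge to that of $\lgo$. Along a
subsequence, the ideals $\ker\phi\subset\ker\chi$ of $\lgo_j$ converge to ideals $\ig\subset\lgo'$ of
$\lgo$. Here $\ig$ is solvable, $\lgo/\lgo'$ is abelian, and $\lgo'/\ig$ is a limit of Lie algebras
isomorphic to $\sg$. For any markings we have
\begin{equation}\label{fai}
\fg\subset\ag+\ig.
\end{equation}
Indeed, if $X_j\in\fg_j$ is bounded, then $\phi(X_j)\in\bar\ag$ is bounded with respect to $-B_\sg$.
So it is the image of a bounded sequence in $\ag$.

\begin{proposition}\label{soliton}
Assume that such a limit $\lgo$ has a metric with $\Ric=c(I-E)$, where $c<0$ and $E$ is a
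derivation which vanishes on $\ag$ and has image in $\ag+\ig$. Then $M$ is contractible.
\end{proposition}

\begin{proof}
A central element of a Lie algebra of Killing fields which acts locally transitively has
constant length. By Bochner's formula, its Ricci curvature is nonnegative. We use this twice.

Let $\widetilde A\subset\widetilde G$ be as in Lemma \ref{top}. The adjoint image of $\widetilde A$
is compact, so the Lie algebra of its closure lies in $\ag+\zg(\lgo)$. It also lies in $\ker E$,
where the Ricci curvature is negative modulo $\ag$. So $\widetilde A$ is closed, and
$\widetilde G/\widetilde A$ is an expanding algebraic soliton. Connected homogeneous Einstein
manifolds of negative scalar curvature are diffeomorphic to Euclidean spaces \cite{BL2}, and
by \cite[Theorem 6.3]{LL} so are expanding algebraic solitons. We have $[\ag,\ag]=[\kg,\kg]$. By
Lemma \ref{top}, it therefore suffices to show that the Levi factor of $\lgo$ is $\sg$. Since
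semisimple Lie algebras are rigid, we only need to prove that $\lgo'/\ig$ is semisimple.

Let $\ngo$ be the nilradical of $\lgo$, let $\pg=\hg\oplus\ngo$ be orthogonal, and put
$\theta(X)=\ad X|_\ngo$. By \cite[Theorem 4.6]{LL}, $\ug=\ag\oplus\hg$ is a reductive subalgebra,
$\Ric-cI$ vanishes on $\hg$ and is positive definite on $\ngo$, and
$$
\sum[\theta(Y_i),\theta(Y_i)^t]=0,\qquad
\la\Ric_\ug Y,Y\ra=c|Y|^2+\tfrac14|\theta(Y)+\theta(Y)^t|^2\quad(Y\in\hg).
$$
Here $\{Y_i\}$ is an orthonormal basis of $\hg$, and $\Ric_\ug$ is the Ricci operator of
$\ug/\ag$. In particular, $\ngo$ is the image of $E$.

Suppose that $X\in\zg(\ug)$ and that $\ad X$ has purely imaginary spectrum. The first identity
gives $\sum|[\theta(Y_i)^t,\theta(X)]|^2=\sum|[\theta(Y_i),\theta(X)]|^2=0$. So $\theta(X)$ is
normal, hence skew-symmetric, and the same holds for $\theta(X_\hg)$. The second identity and
Bochner's formula force $X_\hg=0$. Since $\rad\lgo=\zg(\ug)\oplus\ngo$, we conclude:
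\begin{equation}\label{imag}
X\in\rad\lgo,\quad\operatorname{spec}\ad X\subset i\RR\quad\Longrightarrow\quad
X\in\ag+\ngo\subset\ag+\ig.
\end{equation}

On each irreducible module $W_i$, the radical of $\lgo_j$ commutes with a Levi subalgebra and acts
by real or complex scalars, whose real parts are determined by $\chi$. The weights of $\sg$ on
$W_i$ are linear combinations of roots. So for $X\in\ker\chi$, the real parts of the eigenvalues
of $\ad X$ are bounded by $C\sr(\ad X|_\sg)$, with $C$ depending only on $\ggo$. In the limit they
are bounded by $C\sr(\ad X|_{\lgo'/\ig})$ for all $X\in\lgo'$.

Now let $X\in\lgo'$ project into the nilradical of $\lgo'/\ig$. Then \eqref{imag} applies, so $X$ is
congruent modulo $\ig$ to some $X'\in\ag$ with $\tr(\ad X'|_{\lgo'/\ig})^2=0$. This trace equals
$B_\sg(\phi X',\phi X')$ for every $j$. Hence $X'\in\ker\phi$ for every $j$, and $X\in\ig$. Thus
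$\lgo'/\ig$ has trivial nilradical, and is semisimple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $M$ is not contractible and $J$ is unbounded. After reversing and shifting time,
$J\supset[1,\infty)$.

Every marking has $m\geq2$. Indeed, $\bar\ag=\sg$ would give $\sg=\phi([\kg,\kg])$ and so
$\dim[\kg,\kg]\geq\kappa(\sg)$, contrary to Lemma \ref{top}. Codimension one in $\sg$ is also
impossible, as an $\bar A$-invariant complement would be a central line.

Among the marked asymptotic solutions with $\Theta\geq0$ on $[1,\infty)$, which exist by
Proposition \ref{marked}, choose one with $\dim A$ maximal. By Theorem \ref{average} its brackets
are bounded, so we may assume it is convergent. Let $g$ be the limit, a weak solution on a pair
$(\lgo,\ag)$.

Choose $\lambda_k\geq k$ with $\Theta(\lambda_k)\leq\inf_{[k,\infty)}\Theta+1/k$. A rescaling at
$\lambda_k$ again has nonnegative growth function on $[1,\infty)$. By maximality, its brackets are
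bounded too. Since $j(k)$ may be taken arbitrarily large, along a subsequence
\begin{equation}\label{bdd}
\omega(g(\lambda_k))\leq C/\lambda_k.
\end{equation}

Let $\ngo$ be the intersection of $\fg$ with the nilradical of $\lgo$. Its elements act on $\lgo/\fg$
by nilpotent skew-symmetric maps, hence trivially. So $\ngo$ is a nilpotent ideal, contained in
$\pg_\fg$ and of dimension $d\leq n-m\leq n-2$. We give it the filtration of Lemma \ref{beta}, and
estimate the three factors of
$$
b^h=\vol_g(\pg/\pg_\fg)\cdot\vol_g(\pg_\fg/\ngo)\cdot\vol_g(\ngo)e^{-u}
$$
at $t=\lambda_k$. The first is at least $\lambda_k^m/C$, because $\Theta\geq0$. The third is at least
$\lambda_k^{d-\tr E}/C$, by \eqref{betavol} and \eqref{bdd}.

For the second, write $X\in\pg_\fg$ as $X_1+X_2$ with $X_1\in\ag$ and $X_2\in\rad\lgo$, by
\eqref{fai}. Both $X$ and $X_2$ are $B$-orthogonal to $[\ag,\ag]$, so $X_1\in\zg(\ag)$. Thus $\pg_\fg$
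lies in the solvable algebra $\zg(\ag)+\rad\lgo$. By Lie's theorem, $X\mapsto\sr(\ad X)$ is a
seminorm on it. If $\sr(\ad X)=0$, then $X_1$ acts on $\lgo/\rad\lgo$ nilpotently and semisimply.
So $X\in\rad\lgo$, and hence $X\in\ngo$. We therefore get a fixed norm on $\pg_\fg/\ngo$, which by
\eqref{bdd} is at most $C\lambda_k^{-1}|\cdot|_{g(\lambda_k)}$. So the second factor is at least
$\lambda_k^{n-m-d}/C$.

The three exponents add up to $h$. Hence $b(\lambda_k)\geq\lambda_k/C$, and Proposition \ref{rigid}
gives a limit with $\Ric=c(I-E)$, where $c<0$ and $E$ is a derivation. For $j(k)$ large enough,
this is also the limit of the marked extensions in a rescaling at $\lambda_k$. The image of $E$ is
the limit of $\ngo$, so it lies in the limit of $\fg$. By \eqref{fai} and Proposition
\ref{soliton}, $M$ is contractible, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
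The symmetry group of the lifted data is a closed group of isometries of the universal cover
$M$. It contains $\pi_1\Sigma$ as a cocompact lattice, so its identity component $G$ is
unimodular. Let $J$ be the maximal interval of existence for $L'+HL+\Ric=0$. The constraints
propagate, and the solution descends to a vacuum metric on $J\times\Sigma$.

At a finite endpoint of $J$, $H$ is unbounded. Otherwise $\int|L|^2<\infty$ by \eqref{einstein}, so
$g(t)$ converges to a metric. Then $\Ric$ and $L$ stay bounded, and the solution extends.

In case (i), $J$ is bounded by Theorem \ref{main}, so $H$ decreases from $+\infty$ to $-\infty$. It
is constant on no interval, since $M$ would then be Ricci flat, hence flat. By Hawking's theorem,
timelike curves to the future of a slice with $H<0$ have length at most $n/|H|$ in any globally
hyperbolic development. So no point lies to the future of all the slices. The same holds for
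the past, and $J\times\Sigma$ is the maximal development.

In case (ii), $M$ is diffeomorphic to $\RR^n$. By \cite{BB}, every homogeneous metric on it has
$\scal\leq0$, with equality only if it is flat. The Hamiltonian constraint reads
$|L|^2=H^2+\scal$. If $H$ vanishes at some time, the solution is therefore flat and static.
Otherwise we may assume $H>0$. Then $H$ is bounded to the future, so $J$ is unbounded in that
direction.
\end{proof}

\section{Appendix: The stratum of a nilpotent Lie algebra}

The group $\mathrm{GL}_d(\RR)$ acts on $\Lambda^2(\RR^d)^*\otimes\RR^d$ by
$q\cdot\nu=q\nu(q^{-1}\cdot,q^{-1}\cdot)$, with derivative $\pi$. The structure constant
$\nu_{ab}^c$ has weight $\alpha_{ab}^c=E_{cc}-E_{aa}-E_{bb}$ for the diagonal matrices, which
carry the trace inner product. The following statement collects what we use from
\cite[Section 2]{La}; see also the appendix of \cite{LL}.

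\begin{theorem}\label{strata}
Every nonabelian nilpotent real Lie algebra has a basis for which its bracket $\nu$ and a
diagonal matrix $\beta$, with entries $\beta_1\leq\dots\leq\beta_d$, satisfy:
\begin{itemize}
\item[(i)] $\beta$ is a convex combination of the $\alpha_{ab}^c$. In particular $\tr\beta=-1$ and
$\beta_d\leq1$.
\item[(ii)] $\beta+\|\beta\|^2I$ is positive definite.
\item[(iii)] $\beta_c-\beta_a-\beta_b\geq\|\beta\|^2$ whenever $\nu_{ab}^c\neq0$.
\item[(iv)] For every $s$, all derivations of $\nu$ preserve the sum of the eigenspaces of $\beta$
with eigenvalue at least $s$.
\item[(v)] Let $\nu_0$ be the component of $\nu$ of $\pi(\beta)$-eigenvalue $\|\beta\|^2$, and let
$H_\beta$ be the connected group with Lie algebra $\{\alpha:[\alpha,\beta]=0,\ \tr\alpha\beta=0\}$.
Then $0$ is not in the closure of $H_\beta\cdot\nu_0$.
\end{itemize}
\end{theorem}

\begin{thebibliography}{BGT}

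\bibitem[AK]{AK} D. V. Alekseevskii, B. N. Kimel'fel'd, Structure of homogeneous Riemannian
spaces with zero Ricci curvature, {\it Funct. Anal. Appl.} 9 (1975).

\bibitem[BGT]{BGT} J. D. Barrow, G. J. Galloway, F. J. Tipler, The closed-universe recollapse
conjecture, {\it Mon. Not. R. Astron. Soc.} 223 (1986).

\bibitem[BB]{BB} L. B\'erard-Bergery, Sur la courbure des m\'etriques riemanniennes invariantes
des groupes de Lie et des espaces homog\`enes, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 11 (1978).

\bibitem[Be]{Be} A. Besse, {\it Einstein manifolds}, Springer, 1987.

\bibitem[Bo]{Bo} C. B\"ohm, On the long time behavior of homogeneous Ricci flows,
{\it Comment. Math. Helv.} 90 (2015).

\bibitem[BL1]{BL1} C. B\"ohm, R. Lafuente, Immortal homogeneous Ricci flows,
{\it Invent. Math.} 212 (2018).

\bibitem[BL2]{BL2} C. B\"ohm, R. Lafuente, Non-compact Einstein manifolds with symmetry,
{\it J. Amer. Math. Soc.} 36 (2023).

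\bibitem[Bu1]{Bu1} G. A. Burnett, The high-frequency limit in general relativity,
{\it J. Math. Phys.} 30 (1989).

\bibitem[Bu2]{Bu2} G. A. Burnett, Incompleteness theorems for the spherically symmetric
spacetimes, {\it Phys. Rev. D} 43 (1991).

\bibitem[CH]{CH} S. Calogero, J. M. Heinzle, Closed cosmological models that satisfy the strong
energy condition but do not recollapse, {\it Phys. Rev. D} 81 (2010).

\bibitem[FM]{FM} A. Fischer, V. Moncrief, The reduced Einstein equations and the conformal volume
collapse of 3-manifolds, {\it Class. Quantum Grav.} 18 (2001).

\bibitem[GR]{GR} A. G\"odeke, A. D. Rendall, Future geodesic completeness of some spatially
homogeneous solutions of the vacuum Einstein equations in higher dimensions,
{\it Class. Quantum Grav.} 27 (2010).

\bibitem[Gu]{Gu} B. E. Gunara, Future completeness, $C^0$-inextendibility and Cauchy horizons in
homogeneous Einstein spacetimes, arXiv:2609.11979.

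\bibitem[HN]{HN} J. Hilgert, K.-H. Neeb, {\it Structure and geometry of Lie groups},
Springer, 2012.

\bibitem[Is]{Is} R. A. Isaacson, Gravitational radiation in the limit of high frequency II,
{\it Phys. Rev.} 166 (1968).

\bibitem[LL]{LL} R. Lafuente, J. Lauret, Structure of homogeneous Ricci solitons and the
Alekseevskii conjecture, {\it J. Differential Geom.} 98 (2014).

\bibitem[La]{La} J. Lauret, Einstein solvmanifolds are standard, {\it Ann. of Math.} 172 (2010).

\bibitem[LW]{LW} X.-F. Lin, R. M. Wald, Proof of the closed-universe recollapse conjecture for
general Bianchi type-IX cosmologies, {\it Phys. Rev. D} 41 (1990).

\bibitem[Lo]{Lo} J. Lott, Collapsing in the Einstein flow, {\it Ann. Henri Poincar\'e} 19 (2018).

\bibitem[Re]{Re} A. D. Rendall, Global properties of locally spatially homogeneous cosmological
models with matter, {\it Math. Proc. Cambridge Philos. Soc.} 118 (1995).

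\bibitem[Ri]{Ri} H. Ringstr\"om, The future asymptotics of Bianchi VIII vacuum solutions,
{\it Class. Quantum Grav.} 18 (2001).

\bibitem[RU]{RU} H. Rubin, P. Ungar, Motion under a strong constraining force,
{\it Comm. Pure Appl. Math.} 10 (1957).

\bibitem[Sp]{Sp} A. Spiro, A remark on locally homogeneous Riemannian spaces,
{\it Results Math.} 24 (1993).

\end{thebibliography}
\end{document}
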